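# Fibrations of Compact Type in Positive Characteristic: The Equigeneric Form of the Bogomolov–Husemöller Conjecture and Applications

Claude

*Autonomous unpublished manuscript*

## 1. Statement of Results

A. J. de Jong proved [dJ] that every projective variety has a smooth **alteration**: it is the image of a smooth projective variety of the same dimension. His proof fibres the variety in curves and makes the singular fibres semistable. F. Bogomolov and D. Husemöller [BH] conjectured that the singular fibres can be avoided altogether.

**Conjecture** ([BH]; see [BB, Conjecture 1]). *Every projective variety has an alteration which is a tower of smooth projective fibrations of relative dimension one.*

The conjecture is open already for surfaces, and its first difficulty is cohomological. If $Y\to B$ is a smooth projective morphism to a projective curve, the cohomology of the generic fibre is unramified at every point of $B$. In a Lefschetz pencil on a variety of even dimension, by contrast, a nonzero vanishing cycle gives local monodromy of infinite order. No base change or covering of the fibres removes it.

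For surfaces the cohomological condition has a simple geometric meaning. A semistable curve is of **compact type** if its dual graph is a tree. Equivalently, its **geometric genus**, the sum of the genera of its normalized components, equals its arithmetic genus. Thus a semistable fibration has fibres of compact type exactly when it is **equigeneric**, that is, when the geometric genus of the fibres is constant. This holds exactly when the Jacobian of the generic fibre has good reduction everywhere.

The closest earlier work is by F. Buonerba and Bogomolov [BB]. They dominate every threefold by one with a smooth morphism to a curve. Over finite fields, they dominate every variety by a fibration whose only singular fibre has one node. They also take up the equigeneric form of the conjecture for surfaces. They obtain it in negative Kodaira dimension, and leave it open for general K3 surfaces and hypersurfaces of degree at least four [BB, §2].

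Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and $\ell\ne p$ is a prime. We prove the equigeneric form for all surfaces over $k$.

**Theorem 1 (The Compact Type Theorem).** *Let $X$ be a projective surface over $k$. There are a smooth alteration $Y\to X$ and a semistable fibration $Y\to B$ over a smooth projective curve, with smooth generic fibre, all of whose fibres are of compact type. In particular, $\operatorname{Pic}^0_{Y/B}$ is an abelian scheme over $B$.*

The cohomological statement holds in every dimension.

**Theorem 2 (The Unramified Fibration Theorem).** *Let $X$ be a projective variety of dimension $d\geq2$ over $k$. There are an alteration $Y\to X$ and a morphism $Y\to B$ onto a smooth projective curve whose generic fibre is smooth and geometrically connected, and has $\ell$-adic cohomology unramified at every point of $B$.*

For odd $d$ this follows from the Picard–Lefschetz formula. The new content is the case of even $d$, where we prove more.

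**Theorem 3 (The Pencil Theorem).** *Let $X$ be a projective variety of even dimension $d\geq2$ over $k$. There are a smooth projective morphism $\mathcal Y\to\mathbb A^1$, with geometrically connected fibres of dimension $d-1$, and a dominant morphism $\mathcal Y\to X$, such that the inertia group at $\infty$ acts on the $\ell$-adic cohomology of the generic fibre through a finite quotient.*

We do not prove the Bogomolov–Husemöller conjecture itself. The fibrations of Theorem 1 do have separating nodes, and our method says nothing in characteristic zero. For questions about Jacobians, however, compact type suffices. The Tate conjecture for divisors over finite fields was reduced to surfaces by de Jong and M. Morrow [Mo], and to surfaces with $H^1(\mathcal O)=0$ by X. Yuan [Yu]. We obtain a reduction which removes all places of bad reduction from the conjecture of Birch and Swinnerton-Dyer.

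**Theorem 4 (The Reduction to Abelian Schemes).** *For each prime $p$, the following are equivalent.*

1. *The Tate conjecture for divisors holds for all smooth projective varieties over finite fields of characteristic $p$.*
2. *The Birch–Swinnerton-Dyer conjecture holds for all abelian varieties over global fields of characteristic $p$.*
3. *It holds for the Jacobians over such fields which have good reduction at every place.*
4. *It holds for the Jacobians over the fields $\mathbb F_{p^a}(c)$ which have good reduction at every finite place and potentially good reduction at $\infty$.*

The proof of Theorem 3 has three steps.

1. We alter $X$ so that it carries a function with no critical points outside a smooth ample divisor $D$ (Section 2). Adding a $p$-th power with a large pole along $D$ creates no critical points. After normalization, the level sets form a smooth family over $\mathbb A^1$ (Section 4).
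2. At infinity the family degenerates to an inseparable cover of a cyclic cover of $D$, with isolated singularities. Above the singular points we find Artin–Schreier varieties, called tails (Sections 3 and 5).
3. The cyclic cover and the tails account for the whole middle Betti number of the generic fibre. This forces the monodromy to be finite (Section 6).

Several ingredients have a history. Adding $p$-th powers to move ramification to infinity goes back to S. Abhyankar, and was developed in higher dimension by K. Kedlaya [Ke] and P. Achinger [Ac]. The inseparable covers, their generic singularities, and S. Mori's degeneration of a divisor to a cyclic cover are used by J. Kollár in [Ko, V.5]. A cover branched along a divisor through given critical points appears in [BB, Theorem 2]. Tails at the zeros of a differential are familiar from M. Raynaud's work on the reduction of $p$-covers of curves [Ra]. Our fibres are not Galois covers of a variety with good reduction, so we construct the tails directly. Detecting cohomology on Artin–Schreier charts of a model is familiar from the study of Lubin–Tate spaces, as in [BW].

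## 2. Critical Points of Sections of $p$-th Powers

Varieties are integral. Cohomology is geometric, with coefficients in $\overline{\mathbb Q}_\ell$. We put
$$e=2\ \text{ if }p>2,\qquad e=3\ \text{ if }p=2,$$
so that $p\nmid e$. For an even number of variables $y=(y_1,\dots,y_{2m})$, possibly none, we write
$$Q(y)=y_1y_2+\dots+y_{2m-1}y_{2m}.$$
A reader interested only in surfaces may omit the variables $y$ from Sections 3 and 5.

Let $A$ be a line bundle on a smooth equidimensional $k$-scheme $V$, and let $s\in H^0(V,A^p)$. A local generator of $A$ turns $s$ into a function. Changing the generator multiplies this function by the $p$-th power of a unit. The differentials therefore glue to a section
$$ds\in H^0(V,\Omega^1_V\otimes A^p).$$

**Definition 5.** The **critical ideal** $J(s)$ is the ideal of the zero scheme of $ds$. Its zeros are the **critical points** of $s$. The **Milnor number** of a critical point $P$ is $\mu_P=\dim_k\mathcal O_{V,P}/J(s)$. We call $P$ **simple** if $\dim V$ is even and $\mu_P=1$, or if $\dim V$ is odd and $\mu_P=e-1$.

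These are the smallest possible values, because the Hessian is alternating when $p=2$. If $\dim V=0$, every point is critical and simple.

**Lemma 6 (The Splitting Lemma).** *Let $f\in k[[y,x]]$, where $y$ is an even number of variables and $x$ is a further set of variables. Suppose that $\partial f/\partial y$ vanishes at the origin and that the Hessian in $y$ is invertible there. After a change of the coordinates $y$, keeping $x$, we have $f=Q(y)+h(x)$.*

*Proof.* Solve $\partial f/\partial y=0$ by the implicit function theorem and translate $y$. Then $f-h(x)\in(y)^2$ for some $h$. A linear change makes the quadratic part of this series $Q$. The partial derivatives of $Q$ generate $(y)$, so the terms of higher order can be removed one degree at a time. ∎

**Lemma 7.** *Simplicity depends only on the $3$-jet, and the simple jets are open and dense among the critical $3$-jets. At a simple critical point, the Hessian has corank at most one.*

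*Proof.* Let $j\le2$. By Nakayama's lemma, $\mu_P\le j$ if and only if $\dim_k\mathcal O_P/(J(s)+\mathfrak m_P^3)\le j$. This is an open condition on the $3$-jet. The germs $Q(y)$ and $Q(y)+w^e$ are simple, so the open set is nonempty. Finally, $\mu_P$ is at least one more than the corank. ∎

**Lemma 8 (The Bertini Lemma).** *Suppose that $V$ is projective of dimension $m\ge1$, that $A$ is ample, and that the critical set $\Sigma$ of $s$ is finite. Let $N$ be sufficiently large.*

1. *A general $H\in|A^N|$ is smooth and disjoint from $\Sigma$, and $s|_H$ has only simple critical points.*
2. *Suppose that $m$ is even and that the points of $\Sigma$ are simple. A general $H\in|A^N|$ containing $\Sigma$ is smooth, and $s|_H$ has only simple critical points.*

*Proof.* Let $P\notin\Sigma$. Choose coordinates at $P$ with $x_1=s-s(P)$, and let $\gamma$ be an equation of $H$. The conclusion holds at $P$ unless
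$$\gamma(P)=\partial_2\gamma(P)=\dots=\partial_m\gamma(P)=0.$$
These conditions define a linear space of $3$-jets of codimension $m$. On its open subset $\partial_1\gamma(P)\ne0$, the divisor is a graph $x_1=\psi(x_2,\dots,x_m)$, where the $3$-jet of $\psi$ is an arbitrary critical jet, and $s|_H=s(P)+\psi$. By Lemma 7, the bad jets of $\gamma$ have codimension at least $m+1$.

For large $N$, the sections vanishing on $\Sigma$ surject onto the $3$-jets at every $P\notin\Sigma$. A dimension count now proves both assertions away from $\Sigma$. In (1), a general $H$ avoids $\Sigma$.

For (2), let $P\in\Sigma$. Lemma 6 gives $s=s(P)+Q(y)$. On the smooth germ $y_2=y_1^{e-1}$, this restricts to $s(P)+y_1^e+y_3y_4+\cdots$, which is simple. Hence a general jet vanishing at $P$ is good. For large $N$, all such jets come from sections vanishing on $\Sigma$. ∎

**Definition 9.** A **prepared variety** is a quadruple $(X,A,\sigma,s)$, where $X$ is a smooth projective variety of even dimension $d\geq2$, $A$ is an ample line bundle, $\sigma\in H^0(X,A)$ and $s\in H^0(X,A^p)$, such that:

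1. the divisor $D=\{\sigma=0\}$ is smooth;
2. $s$ has no critical points on $X\setminus D$;
3. $s|_D$ has only simple critical points.

**Proposition 10.** *Every projective variety of even dimension $d\ge2$ has a prepared alteration.*

*Proof.* By [dJ, Theorem 4.1] we may start with a smooth projective variety $X_0$. Choose an ample $A$ such that $A^p$ generates $3$-jets. The critical jets which are not simple have codimension greater than $d$. So a general $s\in H^0(X_0,A^p)$ has only simple critical points.

Apply Lemma 8(2) with $p\nmid N$. This gives a smooth divisor $D_0=\{\sigma_0=0\}\in|A^N|$ through these points. Let $X\to X_0$ be the cyclic cover $\sigma^N=\sigma_0$, and pull back $A$ and $s$. The cover is smooth and connected, it is étale off $D_0$, and it maps $D$ isomorphically to $D_0$. ∎

## 3. The Local Theory: The Tail Theorem

Let $R$ be the ring of integers in a finite extension of $k((\varepsilon))$. We write $\mathfrak m$ for its maximal ideal, $\pi$ for a uniformizer and $|\cdot|$ for the absolute value. We will enlarge $R$ finitely many times without changing notation. A **model** is a flat projective $R$-scheme $\mathcal F$ with smooth generic fibre. Its special fibre is $\mathcal F_0$. The relative dimension $r$ will always be odd.

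**Lemma 11 (The Rescaling Lemma).** *Let $P\in\mathcal F_0$ be a closed point with $\widehat{\mathcal O}_{\mathcal F,P}=R[[x_0,\dots,x_r]]/(G)$. Let $\rho,\rho_0,\dots,\rho_r$ be nonzero elements of $\mathfrak m$ such that*
$$G'(X)=\rho^{-1}G(\rho_0X_0,\dots,\rho_rX_r)$$
*has coefficients in $R$ and nonzero reduction. Then there is a blow-up $\mathcal F'\to\mathcal F$, with centre supported at $P$, which has an open subscheme with $\pi$-adic completion $\operatorname{Spf}R\langle X\rangle/(G')$. The special fibre of this open subscheme lies over $P$.*

*Proof.* Give $\pi$ weight $1$ and $x_i$ weight $a_i=\operatorname{ord}_\pi\rho_i$, and put $N=\max a_i$. Let $I$ be the ideal generated by the monomials in $\pi$ and the $x_i$ of weight at least $N$. It has finite colength, so it defines a subscheme of $\mathcal F$ supported at $P$. Blow it up, and take the chart on which $\pi^N$ generates $I$.

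Modulo any power of $\pi$, this chart lies over an infinitesimal neighbourhood of $P$. We may therefore compute its completion over $\widehat{\mathcal O}_{\mathcal F,P}$, where its ring is generated by the elements $X_i=x_i/\rho_i$. The completion is the quotient of $R\langle X\rangle/(\rho G')$ by its $\pi$-torsion. Since $G'$ has nonzero reduction, this quotient is $R\langle X\rangle/(G')$. ∎

**Definition 12.** The **tail** is the smooth affine $r$-fold
$$\mathsf T:\quad T^p-T=Q(Y)+W^e,\qquad Y=(Y_1,\dots,Y_{r-1}).$$
A closed point $P\in\mathcal F_0$ **carries $j$ tails** if, after enlarging $R$, there is a morphism of models $\mathcal F'\to\mathcal F$ with two properties. It is an isomorphism over the complement of $P$, and $\mathcal F'_0$ has $j$ disjoint open subschemes over $P$, each isomorphic to $\mathsf T$.

**Theorem 13 (The Tail Theorem).** *Suppose that*
$$\widehat{\mathcal O}_{\mathcal F,P}=R[[y,w,t]]\big/\big(t^p-Q(y)-H(w,\lambda t)\big),$$
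*where $H\in R[[w,u]]$, $H(0,0)\in\mathfrak m$, and $0\neq\lambda\in\mathfrak m$. Assume:*

1. *The reduction of $\partial_wH(w,0)$ has order $e-1$ in $k[[w]]$.*
2. *There is a real number $\eta$, with $|\lambda|^{1/e}<\eta\le1$, such that*
$$|\partial_wH|\le|\lambda|\ \Longrightarrow\ |\partial_uH|\geq\eta$$
*at every point $(w,u)$ with coordinates in the maximal ideal of a finite extension of $R$.*

*Then $P$ carries a tail.*

*Proof.* Put $G(w,t)=t^p-H(w,\lambda t)$, and let $\theta\in k[[w]]$ be the reduction of $H(w,0)$.

We first find a line having contact of order $e$ with the curve $G=0$. We seek $w_0,l_0\in\mathfrak m$ and $l_1\in R$, with $l_1=0$ if $p>2$, such that
$$G(w_0+w',\,l_0+l_1w')\equiv0\pmod{w'^{\,e}}.\tag{1}$$
This is a system of $e$ equations in $e$ unknowns. Modulo $\mathfrak m$ it reads
$$l_0^p=\theta(w_0),\qquad\theta'(w_0)=0,\qquad\text{and, if }p=2,\quad l_1^2=\theta^{[2]}(w_0).$$
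Here $\theta^{[2]}$ is the second Hasse derivative. By hypothesis 1, the reduced system has an isolated solution with $w_0=l_0=0$. At that point, the equations and $\pi$ form a system of parameters in a power series ring over $R$. So the equations define a nonzero finite flat $R$-algebra, and (1) has a solution after enlarging $R$.

Use the coordinates $w'=w-w_0$ and $t'=t-l_0-l_1w'$. Since $t'$ enters $H$ only through $\lambda t'$, we have
$$G=t'^{\,p}-\sum_{i,j}g_{ij}\,w'^{\,i}t'^{\,j},\qquad|g_{ij}|\le|\lambda|^j.$$
By (1), $g_{i0}=0$ for $i<e$. The reduction of $g_{e0}$ is the coefficient of $w^e$ in $\theta$, so $g_{e0}$ is a unit.

At the point $(w_0,\lambda l_0)$ we have
$$0=g_{10}=\partial_wH+\lambda l_1\partial_uH,\qquad g_{01}=\lambda\,\partial_uH.$$
Hypothesis 2 therefore gives
$$\eta|\lambda|\le|g_{01}|\le|\lambda|.$$

Enlarge $R$ and choose $\rho,\nu$ with $\rho^{p-1}=g_{01}$ and $g_{e0}\nu^e=\rho^p$. Then
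$$|\nu|=|g_{01}|^{p/(e(p-1))}\le|\lambda|^{1/e}<\eta.$$
Substitute $t'=\rho T$, $w'=\nu W$ and $y=\rho^{p/2}Y$ in $G-Q(y)$, and divide by $\rho^p=g_{01}\rho$. We obtain $T^p-T-Q(Y)-W^e$, together with the remaining terms of the sum. Their coefficients have absolute value at most
$$|\nu|\quad(j=0,\ i>e),\qquad|\nu|/\eta\quad(j=1,\ i\ge1),\qquad|\lambda\rho|/\eta\quad(j\geq2).$$
All three bounds are less than one. Lemma 11 now gives the tail. ∎

For a $k$-scheme $V$, let $\beta(V)$ denote the rank of the natural map $H^r_c(V)\to H^r(V)$.

**Lemma 14.** *We have $\beta(\mathsf T)\geq(p-1)(e-1)$.*

*Proof.* The tail is an Artin–Schreier cover of $\mathbb A^r$. Each of the $p-1$ nontrivial characters $\psi$ of $\mathbb F_p$ contributes the cohomology of the sheaf $\mathcal L_\psi(Q(Y)+W^e)$ as a direct summand. By the Künneth formula, it suffices to treat the two kinds of factors.

The sheaf $\mathcal L_\psi(W^e)$ on $\mathbb A^1$ is totally wild at infinity, with Swan conductor $e$. So $H^*_c\to H^*$ is an isomorphism, and both groups are concentrated in degree one, of dimension $e-1$.

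For $\mathcal L_\psi(Y_1Y_2)$ on $\mathbb A^2$, the map $H^*_c\to H^*$ is an isomorphism of one-dimensional spaces in degree two. Indeed, the Fourier transform of the constant sheaf is a skyscraper of rank one, and the transforms with and without supports agree [La, 1.3.1.1]. ∎

**Proposition 15 (The Counting Criterion).** *Let $\mathcal F$ be a model with generic fibre $F$, and let $V\subseteq\mathcal F_0$ be a smooth open subscheme. If $\beta(V)\geq b_r(F)$, then inertia acts trivially on $H^r(F)$.*

*Proof.* The model is smooth along $V$. So the complex of nearby cycles $R\Psi$ restricts on $V$ to the constant sheaf, with trivial inertia action. The natural map factors equivariantly as
$$H^r_c(V)\longrightarrow H^r(\mathcal F_0,R\Psi)=H^r(F)\longrightarrow H^r(V).$$
The hypothesis forces the first arrow to be surjective. ∎

## 4. The Global Theory I: A Pencil with One Singular Fibre

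Fix a prepared variety $(X,A,\sigma,s)$ and put $r=d-1$. Since all critical points of $s$ lie on $D$, there is an integer $M\ge1$ such that, locally on $X$,
$$\sigma^M\in J(s).\tag{2}$$
Having fixed $M$, choose a sufficiently large integer $n$ with
$$n>3M+4,\qquad n\equiv-1\pmod{p^2}.\tag{3}$$

**Lemma 16.** *There is a section $\gamma\in H^0(X,A^n)$ such that:*

1. *$Z=\{\sigma=\gamma=0\}$ is smooth of dimension $r-1$ and contains no critical point of $s|_D$;*
2. *$s|_Z$ has only simple critical points;*
3. *at each of these points, $ds=a\,d\sigma+b\,d\gamma$ with $ab\ne0$.*

*Proof.* Choose $\gamma|_D$ by Lemma 8(1), and extend it to $X$ by Serre vanishing. This gives the first two properties.

At a critical point $P$ of $s|_Z$, the differential $ds$ is conormal to $Z$, so $ds=a\,d\sigma+b\,d\gamma$. Here $b\neq0$, because $P$ is not critical for $s|_D$. Replacing $\gamma$ by $\gamma+\sigma\gamma_1$ replaces $a$ by $a-b\gamma_1(P)$. A general $\gamma_1\in H^0(X,A^{n-1})$ makes all these numbers nonzero. ∎

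Let $t$ be the tautological section on the total space of $A$. Define $\mathcal Y\to\mathbb A^1$ to be the family with fibres
$$F_c:\qquad t^p=s,\qquad\gamma=c\,\sigma^n+\sigma^{n-1}t.\tag{4}$$

**Proposition 17.** *The morphism $\mathcal Y\to\mathbb A^1$ is smooth and projective, and $\mathcal Y\to X$ is dominant. Every geometric fibre $F_c$ is connected of dimension $r$, and $H^i(X)\to H^i(F_c)$ is an isomorphism for $i<r$.*

*Proof.* The scheme $\mathcal Y$ is finite over $X\times\mathbb A^1$, hence projective over $\mathbb A^1$. Over $X\setminus D$ we can solve (4) for $t$ and $c$, so $\mathcal Y\to X$ is dominant.

We check that the two equations have independent differentials on every fibre. The differential of $t^p-s$ is $-ds$, which does not involve $dt$.

- Over $X\setminus D$, we have $ds\neq0$, and the second equation has nonzero derivative in $t$.
- Over $D$, the fibre lies above $Z$, and the differential of the second equation is $d\gamma$. At a point which is not critical for $s|_Z$, we have $ds\wedge d\gamma\ne0$. At a critical point the same holds because $a\neq0$.

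Finally, $F_c$ is universally homeomorphic to the ample divisor
$$(\gamma-c\sigma^n)^p=\sigma^{p(n-1)}s$$
in $X$. The complement of this divisor is smooth and affine. The weak Lefschetz theorem gives the assertion about cohomology, and the case $i=0$ gives connectedness. ∎

## 5. The Global Theory II: The Fibre at Infinity

Put $c=\varepsilon^{-n}$ and $R=k[[\varepsilon]]$. In the total space of $A\oplus A$ over $X_R$, with tautological sections $\tau$ and $t$, define
$$\mathcal F:\qquad\sigma=\varepsilon\tau,\qquad t^p=s,\qquad\gamma=\tau^n+\sigma^{n-1}t.\tag{5}$$
This scheme is finite over $X_R$. Its generic fibre $F$ is $F_c$. Its special fibre is the cover $t^p=s$ of the smooth projective variety
$$C=\{\sigma=0,\ \tau^n=\gamma\}.$$
Here $C$ is the cyclic cover of $D$ of degree $n$ branched along $Z$. Both fibres of $\mathcal F$ have the expected dimension, so $\mathcal F$ is flat, and hence a model.

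The special fibre is universally homeomorphic to $C$. It is smooth except above the critical points of $s|_C$, which are of two kinds.

1. **Interior points** lie above the critical points of $s|_D$. The cover $C\to D$ is étale there, so each has Milnor number $e-1$.
2. **Base points** lie above the critical points of $s|_Z$. At such a point, Lemma 6 gives $s|_D=Q(y)+h(\gamma)$ with $h'(0)=b\ne0$. Thus $s|_C=Q(y)+h(\tau^n)$, and the Milnor number is $n-1$.

We use the same names for the corresponding points of $\mathcal F_0$. Let $\mu$ be the sum of all their Milnor numbers.

**Proposition 18 (The Betti Number Formula).** *We have $b_r(F)=b_r(C)+(p-1)\mu$.*

*Proof.* Let $\alpha=c_1(A)$. In the total space of $A$, the variety $F$ is cut out by a section of $A^p\oplus A^n$, and $C$ by a section of $A\oplus A^n$. Their total Chern classes are therefore
$$c(T_F)=\frac{c(T_X)(1+\alpha)}{(1+p\alpha)(1+n\alpha)},\qquad c(T_C)=\frac{c(T_X)}{1+n\alpha}.$$
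Their fundamental classes push forward to $pn\alpha$ and $n\alpha$ on $X$. Hence
$$\chi(F)=\int_Cc(T_C)\,\frac{p(1+\alpha)}{1+p\alpha}=\chi(C)+(p-1)\int_C\frac{c(T_C)}{1+p\alpha}.$$
The last integral equals $(-1)^r\int_Cc_r(\Omega^1_C\otimes A^p)=(-1)^r\mu$.

It remains to see that $b_i(F)=b_i(C)$ for $i\ne r$. The equations $\sigma=\varepsilon\tau$ and $\gamma=\tau^n$ define a smooth projective $R$-scheme. Its special fibre is $C$, and its generic fibre is an ample divisor in $X$. So $b_i(C)=b_i(X)=b_i(F)$ for $i<r$. Poincaré duality gives the case $i>r$. ∎

**Proposition 19.** *Each interior point carries a tail.*

*Proof.* Let $P$ be an interior point. The section $\gamma$ does not vanish at $P$, and $p\nmid n$. So there is a formal generator of $A$ for which $\gamma=1$ and $\tau(P)=1$.

By Lemmas 6 and 7, there are formal coordinates $(y,w,z)$ on $X$, with $z=\sigma$, such that
$$s=t_0^p+Q(y)+h(w,z),\qquad t_0\in k,\quad h(0,0)=0.$$
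Since the critical point of $s|_D$ is simple, $\partial_wh(w,0)$ has order $e-1$. The critical ideal does not depend on the generator of $A$, so (2) gives
$$z^M\in(\partial_wh,\ \partial_zh).\tag{6}$$

Let $\varphi(v)=1-v/n+\cdots\in k[[v]]$ be the solution of $\varphi^n+v\varphi^{n-1}=1$, and put $\lambda=\varepsilon^{n-1}$. The first and third equations of (5) say that $\tau=\varphi(\lambda t)$ and $z=\varepsilon\varphi(\lambda t)$. With $t=t_0+t'$, the second equation becomes
$$t'^{\,p}=Q(y)+H(w,\lambda t'),$$
where
$$H(w,u)=h\big(w,z(u)\big),\qquad z(u)=\varepsilon\,\varphi(\lambda t_0+u).$$
Hypothesis 1 of Theorem 13 holds, because $H(w,0)$ reduces to $h(w,0)$.

For $|u|<1$ we have $|z(u)|=|z'(u)|=|\varepsilon|$. By (6),
$$\max(|\partial_wh|,|\partial_zh|)\geq|\varepsilon|^M$$
at every point $(w,z(u))$ with $|w|,|u|<1$. Suppose that $|\partial_wH|\le|\lambda|$. Since $|\lambda|<|\varepsilon|^M$, we must have $|\partial_zh|\geq|\varepsilon|^M$, and therefore
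$$|\partial_uH|\geq|\varepsilon|^{M+1}.$$
Take $\eta=|\varepsilon|^{M+1}$. By (3), $(n-1)/e>M+1$, so $|\lambda|^{1/e}<\eta$. Thus hypothesis 2 holds as well. ∎

**Proposition 20.** *Each base point carries $(n-1)/(e-1)$ tails.*

*Proof.* Choose a local generator of $A$. By Lemmas 6 and 16, there are formal coordinates $(y,z,x)$ on $X$, with $z=\sigma$ and $x=\gamma$, such that
$$s=t_0^p+Q(y)+h(z,x),\qquad h=az+bx+\text{(terms of order at least two)},\qquad ab\neq0.$$
With $t=t_0+t'$, the completed local ring of $\mathcal F$ is the quotient of $R[[y,\tau,t']]$ by the equation
$$t'^{\,p}=Q(y)+h\big(\varepsilon\tau,\ \tau^n+(\varepsilon\tau)^{n-1}(t_0+t')\big).$$

Enlarge $R$, choose $\xi$ with $\xi^{n-1}=\varepsilon$, and put $\kappa=\xi^n$. Apply Lemma 11 with
$$\tau=\xi v,\qquad t'=\kappa^{1/p}\,\tilde t,\qquad y=\kappa^{1/2}\,\tilde y,$$
dividing the equation by $\kappa$. Put $\lambda=\kappa^{\,n-2+1/p}$. The new chart is
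$$\tilde t^{\,p}=Q(\tilde y)+\widetilde H(v,\lambda\tilde t),$$
where
$$\widetilde H(v,u)=\kappa^{-1}h\Big(\kappa v,\ \kappa\big(v^n+v^{n-1}(\kappa^{n-2}t_0+u)\big)\Big)\equiv av+bv^n+bv^{n-1}u\pmod{\mathfrak m}.$$

Consider the polynomial $a+nbv^{n-1}$. By (3), the integer $n-1$ is prime to $p$ if $p>2$, and is twice an odd number if $p=2$. In both cases the polynomial has $(n-1)/(e-1)$ distinct roots. Each is nonzero and has multiplicity $e-1$.

Let $v_1$ be a root, and let $t_1^p=av_1+bv_1^n$. At the point $(\tilde y,v,\tilde t)=(0,v_1,t_1)$, the chart has the form required in Theorem 13, with
$$H(w,u)=\widetilde H(v_1+w,\ \lambda t_1+u)-t_1^p.$$
Hypothesis 1 is the statement about the multiplicity of $v_1$. The series $\partial_uH$ is a unit, since its constant term reduces to $bv_1^{n-1}$. So hypothesis 2 holds with $\eta=1$. Each root therefore gives a tail, and these tails lie over distinct points of the chart. ∎

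## 6. The Proofs of the Fibration Theorems

*Proof of Theorem 3.* By Proposition 10 we may assume that $X$ is prepared. Take the family (4). By Proposition 17 and Poincaré duality, inertia at infinity acts trivially on $H^i(F)$ for $i\ne r$.

By Propositions 19 and 20, a singular point of $\mathcal F_0$ with Milnor number $\mu_P$ carries $\mu_P/(e-1)$ tails. After a finite extension of $R$, we can make all these modifications at once. The resulting special fibre contains a smooth open subscheme
$$V=V_0\ \sqcup\ \big(\mu/(e-1)\text{ copies of }\mathsf T\big),$$
where $V_0$ is the smooth locus of $\mathcal F_0$.

The scheme $V_0$ is universally homeomorphic to the complement of a finite set in the smooth projective variety $C$. Since $r\geq1$, the map $H^r_c(V_0)\to H^r(C)$ is surjective. By duality, $H^r(C)\to H^r(V_0)$ is injective. Hence $\beta(V_0)=b_r(C)$. Lemma 14 and Proposition 18 now give
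$$\beta(V)\ \geq\ b_r(C)+\frac{\mu}{e-1}\,(p-1)(e-1)\ =\ b_r(F).$$
By Proposition 15, an open subgroup of inertia acts trivially on $H^r(F)$. ∎

*Proof of Theorem 2.* For even $d$, take the family of Theorem 3. For odd $d$, take a Lefschetz pencil on a smooth alteration of $X$. Its fibres have even dimension, so each local monodromy group has order at most two, also when $p=2$ [SGA7, Exposés XV, XVII and XVIII].

In both cases, the cohomology of the generic fibre over $k(c)$ is ramified at finitely many places, with finite local monodromy. By Krasner's lemma, there is a finite Galois extension $k(B)$ of $k(c)$ whose completions contain the finite local extensions which kill this monodromy. Let $Y$ be a projective model over $B$ of the base-changed generic fibre. Replacing $Y$ by the closure of the graph of $Y\dashrightarrow X$ makes it an alteration of $X$ without changing the generic fibre. ∎

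*Proof of Theorem 1.* Take $Y\to B$ from Theorem 2. By the criterion of Néron–Ogg–Shafarevich [ST, Theorem 1], the Jacobian $J$ of the generic fibre has good reduction everywhere.

After a finite extension of the base, any projective model of a smooth curve is dominated by a semistable model [Li, Theorem 2.3]. Its singularities are resolved by chains of rational curves. We may therefore assume that $Y$ is smooth and semistable over $B$, while keeping the morphism to $X$.

For a semistable model, $\operatorname{Pic}^0_{Y/B}$ is the identity component of the Néron model of $J$, so it is an abelian scheme. The toric rank of $\operatorname{Pic}^0$ of a semistable curve is the first Betti number of its dual graph. (For these two facts, see [BLR, §§9.7 and 9.2].) Every dual graph is therefore a tree. ∎

When $r=1$, a tail has genus $(p-1)(e-1)/2>0$, and there is more than one tail. The fibres over infinity therefore remain reducible after every base change. This is why the construction does not give a smooth fibration. The tails are contracted in $X$, so Theorem 1 does not assert that the images of the fibres in $X$ have constant geometric genus.

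## 7. Application: The Conjectures of Tate and Birch–Swinnerton-Dyer

For a smooth projective variety $X$ over a finite field, write $T(X)$ for the Tate conjecture for divisors. For an abelian variety $J$ over a global function field $K$, write $\mathrm{BSD}(J)$ for the equality
$$\operatorname{rank}J(K)=\operatorname{ord}_{s=1}L(J,s).$$
This equality implies the finiteness of the Tate–Shafarevich group and the formula for the leading coefficient [KT]. We use the following known results.

- **(a)** The rank never exceeds the order of vanishing. Both are invariant under isogeny and additive in products [Ta1].
- **(b)** Let $Y$ be a smooth projective surface fibred over a curve, with smooth geometrically connected generic fibre, and let $J$ be the Jacobian of that fibre. Then $T(Y)$ is equivalent to $\mathrm{BSD}(J)$ [Ta1], [Ul].
- **(c)** If there is a dominant rational map $Y\dashrightarrow X$, possibly after a finite extension of the ground field, then $T(Y)$ implies $T(X)$ [Ta2, §5].
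- **(d)** In a given characteristic, the Tate conjecture for all surfaces over finite fields implies it for divisors in all dimensions [Mo, Theorem 4.3].

*Proof of Theorem 4.* Assume statement 1. By (b), applied to regular projective models, BSD holds for every Jacobian. Every abelian variety over an infinite field is an isogeny factor of a Jacobian [Mi, Theorem 10.1]. By (a), equality for the Jacobian forces equality for each factor. This proves statement 2, which contains statements 3 and 4.

Conversely, let $X$ be a smooth projective surface over a finite field of characteristic $p$. We may assume it is geometrically connected. Apply Theorems 1 and 3 over $\overline{\mathbb F}_p$. The resulting varieties and morphisms descend to a finite field.

The Jacobian in Theorem 1 has good reduction everywhere. So statement 3 gives $T(Y)$ by (b), and then $T(X)$ by (c).

The Jacobian in Theorem 3 has good reduction on $\mathbb A^1$. It has potentially good reduction at infinity by [ST, Theorem 2]. So statement 4 gives the Tate conjecture for a smooth projective model of $\mathcal Y$, and again $T(X)$ follows from (c).

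In either case, statement 1 follows from (d). ∎
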